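\documentclass[11pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts, amssymb, amsmath, amsthm, a4wide, cite}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[A Yamabe problem for degenerate Monge--Amp\`ere equations]
{The critical exponent and a Yamabe problem for degenerate Monge--Amp\`ere equations with singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

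\begin{abstract}
We consider $\det D^2u=|u|^p\nu$ with zero boundary values on a bounded convex domain $\Omega\subset\R^n$, where $p>n\geq2$. We characterize the Borel measures $\nu$ for which the associated Sobolev inequality holds. The borderline is represented by $\nu=|w|^{-(n+p+2)}\,d\mathcal L^n$, where $w$ is the Cheng--Yau function of $\Omega$. For this measure the equation is projectively invariant and compactness is lost, as in the Yamabe problem. We prove the counterparts of the theorems of Aubin, Schoen and Obata, for all $p>n\geq2$. Ellipsoids are the only maximizers of the critical Sobolev constant among all bounded convex domains. On every $C^2$ uniformly convex domain the constant is attained, and the critical equation has a nonzero Lipschitz solution. On the ball, the nonzero finite-energy solution for the density $(1-|x|^2)^{-\alpha}$ is unique if $\alpha<(n+p+2)/2$, and unique up to projective automorphisms if $\alpha=(n+p+2)/2$. The main new tool is a Bishop--Gromov type inequality for the sublevel sets of $w$.
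\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper is about supercritical degenerate Monge--Amp\`ere equations whose measures are as singular at the boundary as the Monge--Amp\`ere energy allows.

Throughout, $\Omega\subset\R^n$ is a bounded convex domain and $p>n\geq 2$. Given a nonzero locally finite Borel measure $\nu$ on $\Omega$, we look for nonzero convex Aleksandrov solutions $u\in C(\overline\Omega)$ to
\begin{equation}\label{eq:main}
\det D^2u=|u|^p\nu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\p\Omega.
\end{equation}

\subsection{History and related work}
For the Lebesgue measure, the theory starts with Lions' work \cite{Lions} on the eigenvalue problem $p=n$. When $p>n$, a solution was found by Tso \cite{Tso} on smooth uniformly convex domains and by Le \cite{Le18} on all bounded convex domains, and Zhou \cite{Zhou} showed that it is unique. No value of $p$ is critical, in contrast with the $k$-Hessian equations for $k<n/2$; see \cite{TsoH}.

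General measures were treated by Lu--Zeriahi \cite{LZ} for $p\in\{0,n\}$, and then by Le \cite{LeVar}. For $p>n$, \cite[Theorem 1.1(i)]{LeVar} provides a finite-energy solution when
\begin{equation}\label{eq:Le}
\int_\Omega\dist(\cdot,\p\Omega)^{\frac{p+1}{n+1}}\,d\nu<\infty.
\end{equation}
Gu \cite{Gu} obtained sharp boundary estimates for $\nu=\dist(\cdot,\p\Omega)^{-\alpha}\,d\mathcal L^n$ with $0\leq\alpha<2$. He also showed, with a measure carried by two spheres, that finite energy does not imply uniqueness when $p>n$. For $p>n$, all these measures lie in a range where minimizing sequences are compact.
{\it It is therefore natural to ask how singular $\nu$ can be, and what becomes of existence and uniqueness when compactness is lost.}

\medskip
The answer involves affine geometry. Cheng and Yau \cite{CY} proved that there is a unique convex function $w=w_\Omega\in C^\infty(\Omega)\cap C(\overline\Omega)$ with
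\begin{equation}\label{eq:CY}
\det D^2w=|w|^{-n-2}\quad\text{in }\Omega,\qquad w=0\quad\text{on }\p\Omega.
\end{equation}
It describes the hyperbolic affine sphere asymptotic to the cone over $\Omega$. For the unit ball, $w_{B_1}=-\sqrt{1-|x|^2}$. We will see that the borderline case of \eqref{eq:main} is
\begin{equation}\label{eq:crit}
\det D^2u=|u|^p\,|w_\Omega|^{-(n+p+2)}\quad\text{in }\Omega,\qquad u=0\quad\text{on }\p\Omega.
\end{equation}
Like \eqref{eq:CY} (see Loewner--Nirenberg \cite{LN}), this equation is projectively invariant. For $p=0$, the same equation governs hypersurfaces of constant affine Gaussian curvature; see Nie--Seppi \cite{NS}. For $p>n$, the invariance lets solutions concentrate at the boundary.

The situation resembles the Yamabe problem, with projective maps in place of conformal maps and the ellipsoid in place of the round sphere. There, Aubin \cite{Aubin} and Schoen \cite{Schoen} showed that only the sphere has the largest Sobolev constant, which gives existence, and Obata \cite{Obata} classified the solutions on the sphere. On the ball, \eqref{eq:crit} is also a fully nonlinear relative of the semilinear equation on hyperbolic space studied by Mancini--Sandeep \cite{MS}.

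For the Lebesgue measure, ellipsoids maximize the Monge--Amp\`ere eigenvalue and Sobolev constants at fixed volume, and even at fixed torsional rigidity; see Brandolini--Nitsch--Trombetti \cite{BNT} and Della Pietra et al.\ \cite{DP}. These results do not cover \eqref{eq:crit}, where the measure has infinite mass and depends on $\Omega$ through \eqref{eq:CY}.

\subsection{Standard notions}
We write
\[
N:=n+1,\qquad q:=p+1>N,\qquad \alpha_*:=\frac{n+p+2}{2},\qquad d:=\dist(\cdot,\p\Omega),\qquad\omega_n:=|B_1|.
\]
Let $\K(\Omega)$ be the set of convex $u\in C(\overline\Omega)$ that vanish on $\p\Omega$. The Monge--Amp\`ere measure of $u$ is $\mu_u(E)=|\p u(E)|$, and \eqref{eq:main} means $\mu_u=|u|^p\nu$. The energy, the finite-energy class and the Sobolev constant are
\[
I[u]:=\int_\Omega|u|\,d\mu_u,\qquad \E(\Omega):=\{u\in\K(\Omega):I[u]<\infty\},
\]
\[
S_p[\Omega,\nu]:=\inf_{u\in\E(\Omega)\setminus\{0\}}\frac{I[u]}{\big(\int_\Omega|u|^q\,d\nu\big)^{N/q}}.
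\]
The critical measure and the critical Sobolev constant are
\[
\nu_\Omega:=|w_\Omega|^{-(n+p+2)}\,d\mathcal L^n,\qquad Y_p[\Omega]:=S_p[\Omega,\nu_\Omega].
\]
The Macbeath region at $x\in\Omega$ is
\[
M(x):=x+\tfrac12D(x),\qquad\text{where }D(x):=(\Omega-x)\cap(x-\Omega).
\]
We call $\Omega$ {\it $C^2$ uniformly convex} if $\p\Omega$ is $C^2$ with positive principal curvatures. The letters $c,C$ stand for positive constants whose values may vary.

\subsection{Main results}
We begin with arbitrary measures.

\begin{thm}[Sobolev inequality and existence for general Borel measures]\label{thm:general}
Let $\Omega\subset\R^n$ be a bounded convex domain, $p>n$, and let $\nu$ be a nonzero locally finite Borel measure on $\Omega$. Set $\Theta_\nu(x):=|M(x)|^{q/N}\nu(M(x))$.
\begin{itemize}
\item[(i)] We have $S_p[\Omega,\nu]>0$ if and only if $\Theta_\nu$ is bounded. More precisely,
\[
c(n)\big(\sup_\Omega\Theta_\nu\big)^{-N/q}\leq S_p[\Omega,\nu]\leq C(n)\big(\sup_\Omega\Theta_\nu\big)^{-N/q}.
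\]
\item[(ii)] If $\Theta_\nu(x)\to0$ as $d(x)\to0$, then $S_p[\Omega,\nu]$ is attained, and \eqref{eq:main} has a nonzero solution in $\E(\Omega)$.
\end{itemize}
\end{thm}

\begin{cor}[The critical exponent for distance-weighted measures]\label{cor:dist}
Let $\Omega$ be $C^2$ uniformly convex, $p>n$, and $\nu=d^{-\alpha}\,d\mathcal L^n$. Then $S_p[\Omega,\nu]>0$ if and only if $\alpha\leq\alpha_*$. For every $\alpha<\alpha_*$, problem \eqref{eq:main} has a nonzero convex solution in $C^{0,1}(\overline\Omega)$.
\end{cor}

\begin{rem}
Condition \eqref{eq:Le} implies the hypothesis of Theorem \ref{thm:general}(ii), because $|M(x)|\leq Cd(x)$ and $d$ is comparable to $d(x)$ on $M(x)$. In Corollary \ref{cor:dist}, \eqref{eq:Le} only covers $\alpha<(n+p+2)/(n+1)$. For $\nu=\nu_\Omega$, Lemma \ref{lem:Mac} shows that $\Theta_\nu$ lies between two positive constants. Thus $\nu_\Omega$ is on the borderline in every bounded convex domain.
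\end{rem}

Theorem \ref{thm:general} is proved in Section \ref{sec:general}, and Corollary \ref{cor:dist} in Section \ref{sec:Lip}.

\medskip
The next two theorems are our main results. The first needs no regularity of $\p\Omega$.

\begin{thm}[Ellipsoids maximize the critical Sobolev constant]\label{thm:Aubin}
For every bounded convex domain $\Omega\subset\R^n$ $(n\geq2)$ and every $p>n$,
\[
0<c(n)\leq Y_p[\Omega]\leq Y_p[B_1].
\]
Moreover, $Y_p[\Omega]=Y_p[B_1]$ if and only if $\Omega$ is an ellipsoid.
\end{thm}

\begin{thm}[Existence for the critical equation]\label{thm:exist}
Let $\Omega\subset\R^n$ $(n\geq2)$ be $C^2$ uniformly convex and let $p>n$. Then $Y_p[\Omega]$ is attained, and \eqref{eq:crit} has a nonzero convex solution $u\in C^\infty(\Omega)\cap C^{0,1}(\overline\Omega)$.
\end{thm}

\begin{rems}\leavevmode
\begin{itemize}
\item The function $w_\Omega$ also solves \eqref{eq:crit}, but its energy is infinite. On a $C^2$ uniformly convex domain, $|w_\Omega|$ is comparable to $d^{1/2}$.
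\item We do not know on which nonsmooth domains $Y_p[\Omega]$ is attained, nor which domains minimize it. The simplex is a natural candidate, by analogy with Le's conjecture for the eigenvalue \cite[Conjecture 1.5]{Le18}, which was proved in the plane in \cite{Gu2}.
\end{itemize}
\end{rems}

Both theorems are proved in Section \ref{sec:final}.

\medskip
On the ball, finite energy gives uniqueness all the way up to the critical exponent, where a continuum of solutions appears. For $a,x\in B_1$, let $d_{\mathbb H}(x,a)$ be the hyperbolic distance in the Klein model:
\[
\cosh d_{\mathbb H}(x,a)=\frac{1-a\cdot x}{\sqrt{(1-|a|^2)(1-|x|^2)}}.
\]

\begin{thm}[Classification of finite-energy solutions on the ball]\label{thm:ball}
Let $p>n\geq2$ and $\alpha\leq\alpha_*$. Consider
\begin{equation}\label{eq:ball}
\det D^2u=|u|^p(1-|x|^2)^{-\alpha}\quad\text{in }B_1,\qquad u\in\E(B_1)\setminus\{0\}.
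\end{equation}
\begin{itemize}
\item[(i)] If $\alpha<\alpha_*$, then \eqref{eq:ball} has exactly one solution, and it is radial.
\item[(ii)] If $\alpha=\alpha_*$, then there is a positive nonincreasing function $f_0$ on $[0,\infty)$, tending to $0$ at infinity, such that the solutions to \eqref{eq:ball} are exactly
\[
u_a(x)=-\sqrt{1-|x|^2}\;f_0\big(d_{\mathbb H}(x,a)\big),\qquad a\in B_1.
\]
They all attain $Y_p[B_1]$.
\end{itemize}
\end{thm}

\begin{rem}
For $p=n+2$, the function $2^{n/2}(|x|^2-1)$ solves the critical equation. Hence in this case
\[
u_a(x)=2^{n/2}\sqrt{1-|a|^2}\;\frac{|x|^2-1}{1-a\cdot x},\qquad
Y_{n+2}[B_1]=2^n\Big(\frac{2\omega_n}{n+2}\Big)^{\frac2{n+3}}.
\]
\end{rem}

Theorem \ref{thm:ball} is proved in Section \ref{sec:ball}.

\medskip
The geometric input for Theorem \ref{thm:Aubin} is the following comparison. Its normalization can always be achieved by dilating $\Omega$.

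\begin{thm}[Volume comparison for the Cheng--Yau function]\label{thm:BG}
Let $\Omega\subset\R^n$ $(n\geq 2)$ be a bounded convex domain with $\max|w_\Omega|=1$. For $0<t<1$, set
\[
m(t):=\mu_{w_\Omega}(\{w_\Omega<-t\}),\qquad m_0(t):=\omega_n(t^{-2}-1)^{n/2}.
\]
Then $m/m_0$ is nondecreasing on $(0,1)$ and tends to $1$ as $t\to1$. Moreover, $m\equiv m_0$ if and only if $\Omega$ is an ellipsoid.
\end{thm}

The sublevel sets of $w_\Omega$ correspond to the caps cut from the affine sphere by parallel hyperplanes. The classical Bishop--Gromov theorem applies to the geodesic balls of its Blaschke metric; see, for example, \cite{Th}. We work with caps because they are convex, which is what the Monge--Amp\`ere energy requires. Theorem \ref{thm:BG} is proved in Section \ref{sec:BG}.

\subsection{Ingredients of the proofs}
Theorem \ref{thm:general} is in the spirit of Adams' trace theorem \cite{Adams}. It follows from a Hardy inequality with weight $|w_\Omega|^{-2N}$, and from the fact that functions in $\K(\Omega)$ vary by a bounded factor on Macbeath regions.

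For Theorem \ref{thm:ball}, we apply the moving plane method \cite{GNN} to $u/w$, using hyperbolic reflections. Two radial solutions are then compared through a Pohozaev function, a technique from \cite{KYY,SW}.

For Theorem \ref{thm:BG}, Minkowski's second inequality and the Cauchy--Schwarz inequality give a second order differential inequality for the volume of the sublevel sets. Similar combinations yield monotone quantities for curvature flows; see Andrews \cite{An}. The exponent in \eqref{eq:CY} allows us to integrate this inequality in a sharp form.

For Theorem \ref{thm:Aubin}, we transplant the solution on the ball along the level sets of $w_\Omega$, as in Cheng's eigenvalue comparison \cite{Cheng}, and convexify it as in \cite{DP}. The test function is global, so no distinction between low and high dimensions arises. Theorem \ref{thm:exist} then follows by concentration-compactness \cite{LionsCC}.

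\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:prelim} contains the energy identities and the basic estimates for $w_\Omega$. Section \ref{sec:general} treats general measures. Section \ref{sec:crit} gives the compactness and boundary estimates needed at the critical exponent. The ball is studied in Section \ref{sec:ball}, and general domains in Section \ref{sec:domains}.

\section{The Monge--Amp\`ere energy and the Cheng--Yau function}\label{sec:prelim}

The identities in the first lemma appear in \cite[Lemma 2.2]{Zhou} and \cite[Lemma 4.1]{DP}, and a convexification estimate like (ii) is in \cite[Section 6]{DP}. We include a short proof.

\begin{lem}[Energy identities]\label{lem:energy}
Let $v\in C(\overline\Omega)$ be negative in $\Omega$ and zero on $\p\Omega$. Let $\hat v$ be its convex envelope, $v^*(y):=\max_{x\in\overline\Omega}(x\cdot y-v(x))$, and $L:=\max|v|$. For $0\leq t\leq L$, let $h_t$ be the support function of $\{v\leq-t\}$. Then $\hat v\in\K(\Omega)$, and the following hold.
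\begin{itemize}
\item[(i)] $I[\hat v]=N\int_{\R^n}(v^*-h_0)\,dy$.
\item[(ii)] If $t\mapsto h_t(\theta)$ is absolutely continuous on $[0,L]$ for each $\theta\in\Sp$, then
\[
I[\hat v]\leq\frac1n\int_0^L\int_{\Sp}|\p_th_t|^{-n}\,d\theta\,dt.
\]
\item[(iii)] If $v$ is convex, then $\mu_v(\{v<-t\})=\frac1n\int_{\Sp}|\p_t^+h_t|^{-n}\,d\theta$ for $0<t<L$.
\end{itemize}
\end{lem}

\begin{proof}
If $\varpi$ is a concave nondecreasing modulus of continuity of $v$, then $-\varpi(d)$ is a convex minorant of $v$. Hence $\hat v\in\K(\Omega)$. Also,
\[
\hat v^*(y)=v^*(y)=\max_{0\leq\tau\leq L}\,(h_\tau(y)+\tau).
\]
Under the hypothesis of (ii), for $r>0$ this gives
\[
(v^*-h_0)(r\theta)=\max_\tau\int_0^\tau(1-r|\p_th_t(\theta)|)\,dt\leq\int_0^L(1-r|\p_th_t(\theta)|)_+\,dt.
\]
Since $N\int_0^\infty(1-rk)_+r^{n-1}\,dr=k^{-n}/n$, we obtain
\begin{equation}\label{eq:level}
N\int_{\R^n}(v^*-h_0)\,dy\leq\frac1n\int_0^L\int_{\Sp}|\p_th_t|^{-n}\,d\theta\,dt.
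\end{equation}

Suppose that $v$ is convex. Then $h_t(\theta)$ is continuous and concave in $t$, so \eqref{eq:level} is an equality. Moreover, $r\theta\in\p v(\{v<-t\})$ exactly when $\tau\mapsto rh_\tau(\theta)+\tau$ has a maximum point in $(t,L]$. This is true if $r|\p_t^+h_t(\theta)|<1$ and false if $r|\p_t^+h_t(\theta)|>1$, which proves (iii). Integrating (iii) in $t$ gives (i) for convex $v$. Applying this to $\hat v$ gives (i) in general, and (ii) follows from \eqref{eq:level}.
\end{proof}

By (iii), the energy splits exactly under truncation: for $u\in\K(\Omega)$ and $\e>0$,
\begin{equation}\label{eq:split}
I[u]=I[\max\{u,-\e\}]+\int_\Omega(|u|-\e)_+\,d\mu_u.
\end{equation}
Identify an affine function $l(x)=z-y\cdot x$ with its coefficients in $\R^N$. Then (i) reads
\begin{equation}\label{eq:affine}
I[u]=N\,\big|\{l:\ l\geq0\text{ in }\Omega,\ \ l(x)<|u(x)|\text{ for some }x\in\Omega\}\big|.
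\end{equation}

\medskip
{\bf Projective invariance.} Let $A\in GL(N,\R)$ with $|\det A|=1$, and write $A(x,1)=\ell(x)(Tx,1)$. We call $T$ a projective map of $\Omega$ if $\ell>0$ on $\overline\Omega$. In that case $T\Omega$ is a bounded convex domain, and we set
\[
(T_*u)(Tx):=u(x)/\ell(x).
\]
The $1$-homogeneous extensions of $u$ and $T_*u$ correspond under $A$. Hence $T_*$ maps $\K(\Omega)$ onto $\K(T\Omega)$, and it preserves $I$ by \eqref{eq:affine}. We have the classical formulas (see \cite{LN})
\[
|\det DT|=\ell^{-N},\qquad \big(\det D^2T_*u\big)(Tx)=\ell(x)^{n+2}\det D^2u(x).
\]
They give $T_*w_\Omega=w_{T\Omega}$. With $w=w_\Omega$, it follows that the functions $u/w$ and $|w|^{n+2}\det D^2u$ and the measure $|w|^{-N}dx$ are invariant. Since
\[
\int_\Omega|u|^q\,d\nu_\Omega=\int_\Omega(u/w)^q\,|w|^{-N}\,dx,
\]
we conclude that $Y_p[T\Omega]=Y_p[\Omega]$, and that $T_*$ maps solutions of \eqref{eq:crit} to solutions.

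\medskip
{\bf Comparison.} Let $v\in C^2(\Omega)\cap C(\overline\Omega)$ be convex and negative in $\Omega$, with $\det D^2v=|v|^{-n-2}$. Then $v\leq w_\Omega$. Indeed, at a positive maximum of $v-w_\Omega$ we would have $D^2v\leq D^2w_\Omega$, and so $|v|\geq|w_\Omega|$, which is absurd. Thus $|w_\Omega|$ increases with $\Omega$.

Together with $w_{s\Omega}(sx)=s^{n/N}w_\Omega(x)$, this shows that $w_{\Omega_j}\to w_\Omega$ locally uniformly in $\Omega$ when $\Omega_j\to\Omega$ in the Hausdorff distance. Comparison with inner and outer tangent balls gives
\begin{equation}\label{eq:sqrt}
c(\Omega)\,d^{1/2}\leq|w_\Omega|\leq C(\Omega)\,d^{1/2}\qquad\text{if $\Omega$ is $C^2$ uniformly convex.}
\end{equation}
On a general domain, $w_\Omega$ is controlled by the Macbeath regions. See \cite{BH} for related comparisons obtained by compactness.

\begin{lem}\label{lem:Mac}
Let $x\in\Omega$ and $w=w_\Omega$.
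\begin{itemize}
\item[(i)] For every $u\in\K(\Omega)$, and in particular for $w$ and $-d$, we have $\frac12|u(x)|\leq|u|\leq\frac32|u(x)|$ on $M(x)$.
\item[(ii)] $c(n)|M(x)|\leq|w(x)|^N\leq C(n)|M(x)|\leq C(n)(\diam\Omega)^{n-1}d(x)$.
\item[(iii)] The polar body of $\Omega-x$ satisfies $|(\Omega-x)^\circ|\leq C(n)/|M(x)|$.
\end{itemize}
\end{lem}

\begin{proof}
If $a\in D(x)$, then by concavity the two numbers $|u(x\pm a/2)|$ are at least $|u(x)|/2$, and their sum is at most $2|u(x)|$. This is (i). The last inequality in (ii) holds because $M(x)$ lies in a slab of width $d(x)$.

The other inequalities are affine invariant. By John's lemma we may assume $x=0$ and $B_1\subset D(0)\subset B_{\sqrt n}$. Then $|\Omega^\circ|\leq\omega_n$, and $|w(0)|\geq1$ by comparison with $B_1$. It remains to bound $|w(0)|$ from above. The convex hull of $\Omega^\circ\cup(-\Omega^\circ)$ is $D(0)^\circ\supset\overline{B_{1/\sqrt n}}$. By multilinearity, there are $a_1,\dots,a_n\in\Omega^\circ$ with $\delta:=|\det(a_1,\dots,a_n)|\geq n^{-n/2}$. The function
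\[
v(z):=-b\prod_{i=1}^n(1-a_i\cdot z)^{1/N},\qquad b:=(N^N\delta^{-2})^{1/(2N)},
\]
is convex and negative in $\Omega$, and $\det D^2v=b^{2N}\delta^2N^{-N}|v|^{-n-2}=|v|^{-n-2}$. Hence $|w(0)|\leq b\leq C(n)$.
\end{proof}

Inequality \eqref{eq:Hardy} below also follows from \cite[Theorem 1.2(ii)]{LeVar}.

\begin{lem}[Hardy inequality]\label{lem:Hardy}
Let $u\in\E(\Omega)$, $w=w_\Omega$ and $f:=u/w$. Then
\begin{equation}\label{eq:Hardy}
\int_\Omega f^N|w|^{-N}\,dx\leq I[u].
\end{equation}
Moreover, $f^N\leq C(n)I[u]$ in $\Omega$, and $f(x)\to0$ as $d(x)\to0$.
\end{lem}

\begin{proof}
For $x\in\Omega$, let $l_x(z):=-w(x)-Dw(x)\cdot(z-x)$. Then $l_x\geq|w|$ in $\Omega$, with equality only at $x$. If $\tau l_x=\tau'l_{x'}$ with $\tau,\tau'>0$, evaluating at $x$ and $x'$ gives $\tau=\tau'$ and $x=x'$. Thus $(x,\tau)\mapsto\tau l_x$ is injective. In coefficients this map is $\tau(Dw,\,x\cdot Dw-w)$, so its Jacobian is $\tau^n|w|\det D^2w=\tau^n|w|^{-N}$. For $0<\tau<f(x)$, the function $\tau l_x$ belongs to the set in \eqref{eq:affine}. This proves \eqref{eq:Hardy}.

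By Lemma \ref{lem:Mac}, $f(x)^N\leq C(n)\int_{M(x)}f^N|w|^{-N}\,dz$ and $M(x)\subset\{d\leq2d(x)\}$. The remaining claims follow.
\end{proof}

\section{Sobolev inequalities and existence for general Borel measures}\label{sec:general}

We first check that minimizers solve the equation. Compare \cite[Theorem 1.3]{LeVar}.

\begin{lem}\label{lem:EL}
Suppose that $u\in\E(\Omega)$ attains $S:=S_p[\Omega,\nu]>0$, with $\int_\Omega|u|^q\,d\nu=1$. Then $S^{1/(p-n)}u$ solves \eqref{eq:main}.
\end{lem}

\begin{proof}
Let $\varphi\in C_c(\Omega)$ and $v_t:=u+t\varphi$ with $|t|$ small. Let $h_0$ be the support function of $\Omega$. Since $\hat v_t\leq v_t<0$ in $\Omega$, Lemma \ref{lem:energy}(i) gives
\[
N\int_{\R^n}(v_t^*-h_0)\,dy\geq S\Big(\int_\Omega|v_t|^q\,d\nu\Big)^{N/q},
\]
with equality at $t=0$. We have $|v_t^*-u^*|\leq|t|\max|\varphi|$. Outside a fixed ball, $v_t^*=u^*$, because the maxima defining them are not attained in $\supp\varphi$. Wherever $u^*$ is differentiable, its maximizer is unique, so $\p_tv_t^*|_{t=0}=-\varphi(Du^*)$. Differentiating at $t=0$, we obtain
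\[
\int_\Omega\varphi\,d\mu_u=\int_{\R^n}\varphi(Du^*)\,dy=S\int_\Omega\varphi|u|^p\,d\nu.
\]
Thus $\mu_u=S|u|^p\nu$, and the lemma follows by homogeneity.
\end{proof}

If $\nu$ has a smooth positive density, then every nonzero solution of \eqref{eq:main} is smooth in $\Omega$, with $D^2u>0$. This follows from Caffarelli's strict convexity and interior regularity theorems \cite{C1,C2}, applied in the sets $\{u<-t\}$, $t>0$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
(i) Let $u\in\K(\Omega)$ be the cone with vertex $(x,-1)$. By Lemma \ref{lem:Mac},
\[
I[u]=|(\Omega-x)^\circ|\leq C(n)/|M(x)|,\qquad\int_\Omega|u|^q\,d\nu\geq2^{-q}\nu(M(x)).
\]
This gives the upper bound.

For the lower bound, let $M'(x):=x+\frac13D(x)\subset M(x)$. If $z=x+a/3$ with $a\in D(x)$, then the points $z\pm2(x-z)$ are $x-a/3$ and $x+a$. Both lie in $\Omega$, so $x\in M(z)$. Let $u\in\E(\Omega)$ and $f=u/w$. Using Lemma \ref{lem:Mac}, Tonelli's theorem and Lemma \ref{lem:Hardy}, we find, with $C=C(n)$,
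\begin{equation}\label{eq:trace}
\begin{aligned}
\int_\Omega|u|^q\,d\nu&\leq C^q\int_\Omega\int_{M'(x)}|u(z)|^q|w(z)|^{-N}\,dz\,d\nu(x)\\
&\leq C^q\int_\Omega|u(z)|^q\,\nu(M(z))\,|w(z)|^{-N}\,dz\\
&\leq C^q\sup\Theta_\nu\int_\Omega f^q|w|^{-N}\,dz\leq C^q\,(\sup\Theta_\nu)\,I[u]^{q/N}.
\end{aligned}
\end{equation}

(ii) Since $\nu$ is locally finite, $\Theta_\nu$ is bounded, and so $S_p[\Omega,\nu]>0$. Let $u_j$ be a minimizing sequence with $\int_\Omega|u_j|^q\,d\nu=1$. By Lemma \ref{lem:Hardy}, $|u_j|\leq C|w|$. Hence a subsequence converges uniformly to some $u\in\K(\Omega)$. By Lemma \ref{lem:energy}(i) and Fatou's lemma, $I[u]\leq S_p[\Omega,\nu]$.

Let $\nu_\delta$ be the restriction of $\nu$ to $\{d<\delta\}$. The region $M(x)$ meets this set only if $d(x)<2\delta$, so $\sup\Theta_{\nu_\delta}\to0$ as $\delta\to0$. By \eqref{eq:trace}, $\int_\Omega|u_j|^q\,d\nu_\delta\to0$ uniformly in $j$. Therefore $\int_\Omega|u|^q\,d\nu=1$ and $u$ is a minimizer. Lemma \ref{lem:EL} gives the solution.
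\end{proof}

By Lemma \ref{lem:Mac}, $C(n)^{-q}\leq\Theta_{\nu_\Omega}\leq C(n)^q$. Hence, for every bounded convex domain,
\begin{equation}\label{eq:Ylower}
Y_p[\Omega]\geq c(n)>0.
\end{equation}

\section{Compactness and boundary estimates at the critical exponent}\label{sec:crit}

\subsection{Minimizing sequences}
Let $u_j$ be a minimizing sequence for $Y_p[\Omega]$ with $\int_\Omega|u_j|^q\,d\nu_\Omega=1$. By \eqref{eq:Hardy}, $1\leq(\sup u_j/w_\Omega)^{q-N}I[u_j]$. So there are points $x_j\in\Omega$ with
\begin{equation}\label{eq:nonvanish}
u_j(x_j)/w_\Omega(x_j)\geq c>0.
\end{equation}
We will move $x_j$ to the origin by a projective map and then use the following lemma.

\begin{lem}[Compactness]\label{lem:cc}
Let $\Omega_j\to\Omega_\infty$ be bounded convex domains converging in the Hausdorff distance, with $0\in\Omega_\infty$. Assume that $Y_p[\Omega_j]=Y\leq Y_p[\Omega_\infty]$ for all $j$. Let $u_j\in\E(\Omega_j)$ satisfy
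\[
\int_{\Omega_j}|u_j|^q\,d\nu_{\Omega_j}=1,\qquad I[u_j]\to Y,\qquad u_j(0)/w_{\Omega_j}(0)\geq c>0.
\]
Then $Y_p[\Omega_\infty]=Y$, and $Y_p[\Omega_\infty]$ is attained.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:Mac} and \ref{lem:Hardy}, $|u_j|^N\leq C\dist(\cdot,\p\Omega_j)$. Hence a subsequence converges locally uniformly in $\Omega_\infty$ to some $u\in\K(\Omega_\infty)$, and $u(0)<0$. By Fatou's lemma,
\[
s:=\int_{\Omega_\infty}|u|^q\,d\nu_{\Omega_\infty}\in(0,1].
\]
Fix $\e>0$. Apply \eqref{eq:split} to $u_j$, and the definition of $Y_p[\Omega_j]$ to $\max\{u_j,-\e\}$. This gives
\[
I[u_j]\geq Y\Big(1-\int_{\Omega_j}(|u_j|^q-\e^q)_+\,d\nu_{\Omega_j}\Big)^{N/q}+\int_{\Omega_j}(|u_j|-\e)_+\,d\mu_{u_j}.
\]
For large $j$, both integrands are supported in a fixed compact subset of $\Omega_\infty$. We let $j\to\infty$, using the weak continuity of Monge--Amp\`ere measures, and then let $\e\to0$. The result is
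\[
Y\geq Y(1-s)^{N/q}+I[u]\geq Y(1-s)^{N/q}+Y_p[\Omega_\infty]s^{N/q}\geq Y\big((1-s)^{N/q}+s^{N/q}\big).
\]
Since $Y>0$, $s>0$ and $N/q<1$, we must have $s=1$ and $I[u]=Y_p[\Omega_\infty]=Y$.
\end{proof}

The next lemma goes back to Benz\'ecri \cite{Ben}.

\begin{lem}\label{lem:blow}
Let $\Omega$ be $C^2$ uniformly convex, and let $x_j\in\Omega$ with $d(x_j)\to0$. Then there are projective maps $T_j$ of $\Omega$ such that $T_jx_j=0$ and $T_j\Omega\to B_1$ in the Hausdorff distance.
\end{lem}

\begin{proof}
Let $\delta_j=d(x_j)$. Choose affine coordinates $(y',y_n)$, centered at the boundary point nearest to $x_j$, in which $x_j=\delta_je_n$ and $\p\Omega$ is given by $y_n=(1+o(1))|y'|^2$ as $y'\to0$, uniformly in $j$. Let $D_j\subset\{y_n>0\}$ be the image of $\Omega$ under $y\mapsto(y'/\sqrt{\delta_j},\,y_n/\delta_j)$, and let $D:=\{y_n>|y'|^2\}$. For each $R>1$, the sets $D_j\cap\{y_n\leq R\}$ converge to $D\cap\{y_n\leq R\}$. By convexity, $|y'|\leq2y_n/\sqrt R$ on $D_j\cap\{y_n\geq R\}$ for large $j$.

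The projective map $P(y):=(2y',\,y_n-1)/(y_n+1)$ sends $D$ onto $B_1$ and $e_n$ to $0$. It sends the parts of $D_j$ and $D$ in $\{y_n\geq R\}$ into the ball of radius $6/\sqrt R$ about $e_n$. Hence $PD_j\to B_1$.
\end{proof}

\subsection{Global Lipschitz estimates}\label{sec:Lip}

\begin{prop}\label{prop:Lip}
Let $\Omega$ be $C^2$ uniformly convex. If $u\in\E(\Omega)\cap C^2(\Omega)$ satisfies $\det D^2u\leq C|u|^pd^{-\alpha_*}$ in $\Omega$, then $u\in C^{0,1}(\overline\Omega)$.
\end{prop}

\begin{proof}
We may assume $u\not\equiv 0$. By Lemma \ref{lem:Hardy} and \eqref{eq:sqrt}, $|u|=o(d^{1/2})$ as $d\to0$. Since $(p-n)/2-\alpha_*=-N$, this gives
\begin{equation}\label{eq:small}
\det D^2u\leq o(1)\,|u|^nd^{-N}\qquad\text{as }d\to0.
\end{equation}
In a strip $\{d<\delta\}$, the function $d$ is $C^2$, and the nonzero eigenvalues of $D^2d$ are $-\kappa_i/(1-\kappa_id)$, where the $\kappa_i$ are the principal curvatures \cite[Section 14.6]{GT}. So for increasing concave $\phi$, the function $-\phi(d)$ is convex there and
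\[
\det D^2(-\phi(d))\geq c(\Omega)\,|\phi''(d)|\,\phi'(d)^{n-1}.
\]

{\bf Step 1: $|u|\leq Ad^\beta$ for each $\beta\in(1/2,1)$.} For $A,\eta>0$, let $\phi(s)=As^\beta+\eta s^{1/2}$. Then $s\phi'\geq\phi/2$ and $s^2|\phi''|\geq\beta(1-\beta)\phi$. Hence
\[
\det D^2(-\phi(d))\geq c_\beta\,\phi(d)^nd^{-N},
\]
with $c_\beta$ independent of $A$ and $\eta$. By \eqref{eq:small}, we can fix $\delta$ so that $\det D^2u<c_\beta|u|^nd^{-N}$ in the strip. Choose $A$ with $A\delta^\beta\geq\max|u|$.

The ratio $|u|/\phi(d)$ tends to $0$ at $\p\Omega$ and is at most $1$ where $d\geq\delta$. Suppose it has a maximum $\theta>1$. At the maximum point, $D^2u\geq\theta D^2(-\phi(d))$, and so $\det D^2u\geq c_\beta|u|^nd^{-N}$. This is a contradiction. Thus $|u|\leq\phi(d)$, and we let $\eta\to0$.

{\bf Step 2: $|u|\leq Ad$.} We have $p-\alpha_*=(p-n)/2-1>-1$. Step 1 with $\beta$ close to $1$ therefore gives $\det D^2u\leq Cd^{\gamma-1}$ for some $\gamma\in(0,1)$. In a thin strip, $v:=-A(d-d^{1+\gamma})$ satisfies $\det D^2v\geq cA^nd^{\gamma-1}$. For large $A$, the maximum principle gives $u\geq v$ in the strip. Hence $|u|\leq Cd$ in $\Omega$, and the convex function $u$ is Lipschitz.
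\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dist}]
By Lemma \ref{lem:Mac} and \eqref{eq:sqrt}, $|M(x)|$ is comparable to $d(x)^{N/2}$. So $\Theta_\nu$ is comparable to $d^{\alpha_*-\alpha}$, and Theorem \ref{thm:general} applies. The density is positive and locally Lipschitz, so the solution is in $C^2(\Omega)$ by \cite{C1,C2}. It is Lipschitz by Proposition \ref{prop:Lip}.
\end{proof}

\section{Uniqueness on the ball}\label{sec:ball}

In this section $\alpha\leq\alpha_*$ and $w=-\sqrt{1-|x|^2}$. Every solution of \eqref{eq:ball} is smooth in $B_1$, and is Lipschitz by Proposition \ref{prop:Lip}. The isometries of $d_{\mathbb H}$ are projective automorphisms of $B_1$, and they act transitively.

\subsection{Radial symmetry}

\begin{lem}\label{lem:sym}
Let $u$ solve \eqref{eq:ball}, and let $f:=u/w$. If $\alpha=\alpha_*$, assume also that $f$ attains its maximum at $0$. Then $f$ is radial and nonincreasing in $|x|$.
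\end{lem}

\begin{proof}
The function $f$ is positive and tends to $0$ at $\p B_1$. The equation reads
\[
|w|^{n+2}\det D^2u=Kf^p,\qquad K:=(1-|x|^2)^{\alpha_*-\alpha}\leq1.
\]
Fix $e\in\Sp$. For $0\leq\lambda<1$, let $R_\lambda$ be the hyperbolic reflection in $\{x\cdot e=\lambda\}$, and set
\[
\Sigma_\lambda:=B_1\cap\{x\cdot e>\lambda\},\qquad f_\lambda:=f\circ R_\lambda,\qquad z_\lambda:=f_\lambda-f.
\]
The function $u_\lambda:=wf_\lambda=(R_\lambda)_*u$ is convex, and $|w|^{n+2}\det D^2u_\lambda=(K\circ R_\lambda)f_\lambda^p$. In $\Sigma_\lambda$ we have $|R_\lambda x|\leq|x|$, and so $K\circ R_\lambda\geq K$. This inequality is strict if $\lambda>0$ and $\alpha<\alpha_*$.

\medskip
{\bf Step 1: A linear inequality.} Let $(a^{ij})$ be the derivative of $\det^{1/n}$ at $D^2u$. By concavity and homogeneity, $a^{ij}X_{ij}\geq(\det X)^{1/n}$ for $X\geq0$, with equality for $X=D^2u$. Put $\chi:=|w|^{-(n+2)/n}$. Then $a^{ij}w_{ij}\geq\chi$, and in $\Sigma_\lambda$,
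\[
a^{ij}(wz_\lambda)_{ij}\geq\chi K^{1/n}\big(f_\lambda^{p/n}-f^{p/n}\big)=\chi\,c_\lambda z_\lambda,\qquad 0\leq c_\lambda\leq\tfrac pn\max\{f,f_\lambda\}^{p/n-1}.
\]
That is,
\begin{equation}\label{eq:lin}
-|w|a^{ij}(z_\lambda)_{ij}+2a^{ij}w_i(z_\lambda)_j+(a^{ij}w_{ij}-\chi c_\lambda)z_\lambda\geq0\quad\text{in }\Sigma_\lambda.
\end{equation}
Note that $z_\lambda=0$ on $\p\Sigma_\lambda$. At a negative minimum of $z_\lambda$, \eqref{eq:lin} forces $c_\lambda\geq1$, while $f_\lambda<f$. Such a point therefore lies in the compact set $Q:=\{f^{p/n-1}\geq n/p\}\subset B_1$.

\medskip
{\bf Step 2: Moving the plane.} By Step 1, $z_\lambda\geq0$ in $\Sigma_\lambda$ for $\lambda$ close to $1$. Let $\lambda_0\geq0$ be the least number such that this holds for all $\lambda\in[\lambda_0,1)$. Then $s\mapsto f(se)$ is nonincreasing on $[\lambda_0,1)$. Suppose that $\lambda_0>0$.

There are $\lambda_j\uparrow\lambda_0$ for which $z_{\lambda_j}$ has a negative minimum at a point of $Q\cap\Sigma_{\lambda_j}$. At a limit of these points, $z_{\lambda_0}$ and its gradient vanish. By the strong maximum principle and Hopf's lemma, $z_{\lambda_0}\equiv0$. This is impossible if $\alpha<\alpha_*$, since then $K\circ R_{\lambda_0}>K$ in $\Sigma_{\lambda_0}$.

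If $\alpha=\alpha_*$, then $R_{\lambda_0}0$ is a maximum point of $f$. By monotonicity, $f$ is constant on the segment from $\lambda_0e$ to $R_{\lambda_0}0$. For $\lambda$ slightly larger than $\lambda_0$, the function $z_\lambda\geq 0$ then vanishes at an interior point, so $z_\lambda\equiv0$. Hence $f$ is invariant under the hyperbolic translation $R_\lambda R_{\lambda_0}$. This contradicts $f\to0$ at $\p B_1$.

Thus $\lambda_0=0$ for every $e\in\Sp$, which proves the lemma.
\end{proof}

\subsection{Uniqueness of radial solutions}

\begin{lem}\label{lem:ODE}
Problem \eqref{eq:ball} has at most one radial solution.
\end{lem}

\begin{proof}
Write a radial solution as $-U(|x|)$. Then $U$ is concave and Lipschitz on $[0,1]$, with $U'<0$ on $(0,1)$, and
\[
(|U'|^n)'=gU^p,\qquad U'(0)=U(1)=0,\qquad g(r):=nr^{n-1}(1-r^2)^{-\alpha}.
\]
Define
\[
P_U:=(1-r)\Big(\frac nN|U'|^N+\frac gq\,U^q\Big)-\frac nN\,U|U'|^n.
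\]
The equation gives
\[
P_U'=\frac{gU^q}{q}\,\psi,\qquad\psi(r):=\frac{(n-1)(1-r)}{r}+\frac{2\alpha r}{1+r}-1-\frac{nq}{N}.
\]
The polynomial $r(1+r)\psi(r)$ has degree at most two and is positive at $0$. It is negative at $1$, because
\[
1+\frac{nq}N-\alpha_*=\frac{(n-1)(q-N)}{2N}>0.
\]
So $\psi$ changes sign exactly once in $(0,1)$, from positive to negative. Also $P_U(0)=0$, and $P_U(1^-)=0$ since $U$ is Lipschitz and $\alpha<q$. Hence $P_U>0$ on $(0,1)$.

Let $\tilde U$ be another radial solution and $\sigma:=\tilde U/U$. We may assume $\sigma(0)\geq1$. If $\sigma(0)=1$, then the formula $|U'|=(\int_0^rgU^p)^{1/n}$ gives $|U'-\tilde U'|(r)\leq C\max_{[0,r]}|U-\tilde U|$ on compact subsets of $[0,1)$, and $U\equiv\tilde U$ by Gronwall's inequality.

Suppose that $\sigma(0)>1$. The same formula shows that $-\sigma'(r)$ has the sign of
\begin{equation}\label{eq:sign}
\int_0^rg(s)U(s)^p\big(\sigma(s)^p-\sigma(r)^n\big)\,ds.
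\end{equation}
Since $p>n$, we have $\sigma'<0$ for small $r>0$. Let $(0,r_1)$ be the largest interval on which $\sigma'<0$. The function $X:=\sigma^qP_U-P_{\tilde U}$ satisfies $X(0)=0$ and $X'=(\sigma^q)'P_U<0$ on $(0,r_1)$. Thus $X(r_1^-)<0$.

If $r_1=1$, then $\sigma$ is bounded and $X(1^-)=0$, a contradiction. If $r_1<1$, then \eqref{eq:sign} vanishes at $r_1$, which forces $\sigma(r_1)<1$. At $r_1$ we also have $\tilde U'=\sigma U'$, so
\[
X(r_1)=\frac nN(\sigma^N-\sigma^q)\,|U'|^n\big(U-(1-r_1)|U'|\big)\geq0
\]
by the concavity of $U$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
(i) The density is comparable to $d^{-\alpha}$. As in the proof of Corollary \ref{cor:dist}, Theorem \ref{thm:general}(ii) gives a solution. Lemmas \ref{lem:sym} and \ref{lem:ODE} give its symmetry and uniqueness.

(ii) Take a minimizing sequence for $Y_p[B_1]$, and move the points $x_j$ in \eqref{eq:nonvanish} to $0$ by hyperbolic isometries. Lemma \ref{lem:cc} with $\Omega_j=\Omega_\infty=B_1$ gives a minimizer. By Lemma \ref{lem:EL}, a multiple of it solves \eqref{eq:ball}.

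For any solution $u$, an isometry moves a maximum point of $u/w$ to $0$. By Lemmas \ref{lem:sym} and \ref{lem:ODE}, the resulting solution is the unique radial one, $u_0$, and $u_0/w$ is nonincreasing in $|x|$. The assertions follow from projective invariance.
\end{proof}

\section{The critical equation on general convex domains}\label{sec:domains}

\subsection{Volume comparison}\label{sec:BG}
We use two classical inequalities; see \cite[Chapters 7 and 10]{Sch}. Let $h$ be the support function of a smooth convex body with positive curvature and volume $V$, and let $\rho$ be the product of its principal radii of curvature. The mixed volume $\mathsf V$ extends multilinearly to smooth functions on $\Sp$, and $n\mathsf V(\phi,h,\dots,h)=\int_{\Sp}\phi\rho\,d\theta$. Minkowski's second inequality states that
\begin{equation}\label{eq:Mink}
\mathsf V(\phi,\phi,h,\dots,h)\,V\leq\mathsf V(\phi,h,\dots,h)^2.
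\end{equation}
It holds for every smooth $\phi$, because it is unchanged when $\phi$ is replaced by $\phi+Ch$, which is a support function for large $C$. The affine isoperimetric inequality states that
\begin{equation}\label{eq:aff}
\Big(\int_{\Sp}\rho^{n/N}\,d\theta\Big)^N\leq n^N\omega_n^2\,V^{n-1},
\end{equation}
with equality exactly for ellipsoids.

\begin{proof}[Proof of Theorem \ref{thm:BG}]
Let $w=w_\Omega$, $\Omega_t:=\{w<-t\}$ and $V(t):=|\Omega_t|$ for $0<t<1$. These sets are smooth with positive curvature. Let $h(t,\theta)$ and $\rho(t,\theta)$ be their support functions and products of principal radii. Set $k:=-\p_th$. Then $k=1/|Dw|$ at the point of $\p\Omega_t$ with outer normal $\theta$.

\medskip
{\bf Step 1: A differential inequality.} In the coordinates $(t,\theta)$ we have $dx=k\rho\,d\theta\,dt$. The gradient $y=Dw=\theta/k$ satisfies $dy=k^{-N}\p_tk\,d\theta\,dt$. Hence \eqref{eq:CY} becomes $\p_tk=t^{-n-2}k^{n+2}\rho$. Moreover,
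\[
-V'=\int_{\Sp}k\rho\,d\theta,\qquad nm=\int_{\Sp}k^{-n}\,d\theta,\qquad m'=t^{-n-2}V'.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\int_{\Sp}\rho\,\p_tk\,d\theta=t^{-n-2}\int_{\Sp}k^{n+2}\rho^2\,d\theta\geq t^{-n-2}\,\frac{(V')^2}{nm}=\frac{V'm'}{nm}.
\end{equation}
Differentiating $V=\mathsf V(h,\dots,h)$ twice and using \eqref{eq:Mink} and \eqref{eq:CS}, we find
\begin{equation}\label{eq:V2}
V''=n(n-1)\mathsf V(k,k,h,\dots,h)-\int_{\Sp}\rho\,\p_tk\,d\theta\leq\frac{n-1}{n}\,\frac{(V')^2}{V}-\frac{V'm'}{nm}.
\end{equation}

\medskip
{\bf Step 2: A first order system.} Let a dot denote $-t\,d/dt$, and define
\[
a:=\frac{\dot V}{nV}>0,\qquad b:=\frac{\dot m}{nm}>0,\qquad\xi:=1+a-b.
\]
We have $b/a=t^{-n-2}V/m$. Since $m=\int_{\Omega_t}|w|^{-n-2}\,dx$, it follows that $b>a$ and that $b/a\to1$ as $t\to1$. Logarithmic differentiation gives
\begin{equation}\label{eq:ratio}
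\frac{\dot b}{b}-\frac{\dot a}{a}=n+2+na-nb=2+n\xi.
\end{equation}
Since $V'<0$, inequality \eqref{eq:V2} says that
\[
\frac{\dot a}{a}=-1-a-b-\eta\qquad\text{for some function }\eta\geq0.
\]
By \eqref{eq:ratio}, $\dot b/b=1-a-b+n\xi-\eta$. Therefore
\[
\dot\xi=\dot a-\dot b=(b-a)\eta-(a+Nb)\xi,
\]
which we write as
\begin{equation}\label{eq:xi}
-t\frac{d}{dt}\big(V^{1/n}m^{N/n}\xi\big)=V^{1/n}m^{N/n}(b-a)\eta\geq0.
\end{equation}

\medskip
{\bf Step 3: Integration.} At its minimum point, $w$ satisfies $\det D^2w=1$. Hence, as $t\to1$, each of $V$, $m$ and $m_0$ is asymptotic to $\omega_n(2(1-t))^{n/2}$. In particular, $m/m_0\to1$. The function $V^{1/n}$ is concave by \eqref{eq:V2} and tends to $0$ as $t\to1$, so $a\leq1/(1-t)$. Thus $\xi=O(1/(1-t))$, and $V^{1/n}m^{N/n}\xi\to0$ as $t\to1$.

It now follows from \eqref{eq:xi} that $\xi\geq0$ on $(0,1)$. Then \eqref{eq:ratio} gives $b/a\geq t^{-2}$. Combining the two,
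\begin{equation}\label{eq:b}
b\leq1+a\leq1+t^2b,\qquad\text{so}\qquad \frac{\dot m}{nm}=b\leq\frac1{1-t^2}=\frac{\dot m_0}{nm_0}.
\end{equation}
This means that $m/m_0$ is nondecreasing in $t$.

\medskip
{\bf Step 4: The case of equality.} An ellipsoid with $\max|w|=1$ is a volume-preserving affine image of $B_1$, and so has $m\equiv m_0$.

Conversely, suppose that $m\equiv m_0$. Then \eqref{eq:b} gives $\xi\equiv0$, and \eqref{eq:xi} gives $\eta\equiv0$. So equality holds in \eqref{eq:CS}, and $\rho k^N$ depends only on $t$. Consequently,
\[
\Big(\int_{\Sp}\rho^{n/N}\,d\theta\Big)^N=nm\,(-V')^n.
\]
Since $V'=t^{n+2}m'$, the functions $m$ and $V$ are the same as for $B_1$, whose sublevel sets are balls. Hence each $\Omega_t$ gives equality in \eqref{eq:aff} and is an ellipsoid. Letting $t\to0$, we see that $\Omega$ is an ellipsoid.
\end{proof}

\subsection{The sharp upper bound and existence}\label{sec:final}

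\begin{proof}[Proof of Theorem \ref{thm:Aubin}]
The lower bound is \eqref{eq:Ylower}, and all ellipsoids have the same constant. After a dilation, we may assume $\max|w_\Omega|=1$.

Let $u_0$ be the radial solution in Theorem \ref{thm:ball}(ii), and let $w_0:=w_{B_1}$. By the equation,
\[
Z_0:=\int_{B_1}|u_0|^q\,d\nu_{B_1}=I[u_0],\qquad\text{so}\qquad Y_p[B_1]=Z_0^{1-N/q}.
\]
Write $u_0=-G(|w_0|)$. Then $G\in C([0,1])\cap C^\infty((0,1))$, $G(0)=0$, and $G'>0$ on $(0,1)$. By Theorem \ref{thm:ball}(ii), the function $F(t):=G(t)/t$ is nondecreasing. Set $\Phi(t):=tF(t)^q$. Then $\Phi(0^+)=0$, $\Phi'>0$ and $\Phi=GF^p$.

\medskip
{\bf Step 1: The test function.} Let $v:=-G(|w_\Omega|)$. By \eqref{eq:CY}, $|v|^q\,d\nu_\Omega=\Phi(|w_\Omega|)\,d\mu_{w_\Omega}$. Hence
\[
\int_\Omega|\hat v|^q\,d\nu_\Omega\geq\int_\Omega|v|^q\,d\nu_\Omega=\int_0^1\Phi'\,m\,dt=:Z.
\]
In the same way, $Z_0=\int_0^1\Phi'm_0\,dt$.

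The function $v$ need not be convex, but $\{v\leq-G(t)\}=\{w_\Omega\leq-t\}$. As functions of the level of $v$, the support functions of these sets are continuous and monotone on $[0,G(1)]$ and smooth in its interior. So Lemma \ref{lem:energy}(ii) applies. Changing variables and using Lemma \ref{lem:energy}(iii) for $w_\Omega$, we obtain
\[
I[\hat v]\leq\int_0^1(G')^N\,m\,dt=:E.
\]

\medskip
{\bf Step 2: An inequality on the ball.} We claim that, for $0\leq s<1$,
\begin{equation}\label{eq:tail}
\int_s^1(G')^Nm_0\,dt\leq\int_s^1\Phi'\,m_0\,dt.
\end{equation}
It suffices to treat $s>0$. We have $G'(t)^nm_0(t)=\mu_{u_0}(\{|w_0|>t\})$, and the equation for $u_0$ reads $\mu_{u_0}=F(|w_0|)^p\mu_{w_0}$. By Tonelli's theorem, the two sides of \eqref{eq:tail} are
\[
\int_{\{|w_0|>s\}}\big(G(|w_0|)-G(s)\big)F(|w_0|)^p\,d\mu_{w_0}
\quad\text{and}\quad
\int_{\{|w_0|>s\}}\big(\Phi(|w_0|)-\Phi(s)\big)\,d\mu_{w_0}.
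\]
Since $\Phi=GF^p$, the second integrand exceeds the first by $G(s)\big(F(|w_0|)^p-F(s)^p\big)\geq0$. This proves \eqref{eq:tail}.

\medskip
{\bf Step 3: Conclusion.} By Theorem \ref{thm:BG}, $\vartheta:=m/m_0$ is nondecreasing and $0<\vartheta\leq1$. For each $\tau\in(0,1)$, the set $\{\vartheta>\tau\}$ is an interval $(s,1)$. Applying \eqref{eq:tail} on this interval and integrating in $\tau$ gives $E\leq Z$. Also $Z\leq Z_0$, with equality only if $\vartheta\equiv1$. Therefore
\[
Y_p[\Omega]\leq\frac{E}{Z^{N/q}}\leq Z^{1-N/q}\leq Z_0^{1-N/q}=Y_p[B_1].
\]
If equality holds, then $Z=Z_0$ because $q>N$. Thus $m\equiv m_0$, and $\Omega$ is an ellipsoid by Theorem \ref{thm:BG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
If $\Omega$ is an ellipsoid, then $Y_p[\Omega]$ is attained by Theorem \ref{thm:ball}(ii). Otherwise, $Y_p[\Omega]<Y_p[B_1]$ by Theorem \ref{thm:Aubin}. In that case, take a normalized minimizing sequence $u_j$ and points $x_j$ as in \eqref{eq:nonvanish}.

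Suppose that $d(x_j)\to0$ along a subsequence, and let $T_j$ be given by Lemma \ref{lem:blow}. By projective invariance, Lemma \ref{lem:cc} applies to $\Omega_j=T_j\Omega$, $\Omega_\infty=B_1$ and the functions $(T_j)_*u_j$. It gives $Y_p[B_1]=Y_p[\Omega]$, a contradiction.

Hence a subsequence of $x_j$ converges to a point $x_\infty\in\Omega$. Lemma \ref{lem:cc}, applied to $\Omega-x_j\to\Omega-x_\infty$, shows that $Y_p[\Omega]$ is attained.

In both cases, a multiple of the minimizer solves \eqref{eq:crit} by Lemma \ref{lem:EL}, and it is smooth in $\Omega$. It is globally Lipschitz by \eqref{eq:sqrt} and Proposition \ref{prop:Lip}.
\end{proof}

\end{document}
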